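\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Blow-up for the defocusing NLW without computer assistance]{Finite-time blow-up for the real-valued defocusing NLW without computer assistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof, with no numerical input, that $\partial_t^2u-\Delta u+u^p=0$ has real solutions that blow up in finite time from smooth, radial, compactly supported data. It applies when $p=3$ and $d\ge6$, when $p=5$ and $d\ge5$, and when $p\ge7$ is odd and $d\ge4$. This range contains all the cases obtained by Cadiot--Ionescu--Palasek with computer assistance, and those obtained by Shao--Wei--Zhang for large $p$.

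The proof rests on a winding argument, which gives an analytic self-similar phase, and on an energy estimate in the radial direction. Our solutions are not discretely self-similar. We therefore reprove the blow-up conclusions of Cadiot--Ionescu--Palasek, but not the existence of their periodic profiles or the values of their frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
Let $p\ge3$ be odd. We study real solutions of
\begin{equation}\label{nlw}
\partial_t^2u-\Delta u+u^p=0,\qquad x\in\R^d .
\end{equation}
With $\alpha:=\frac2{p-1}$, the equation has the scaling symmetry $u\mapsto\lambda^\alpha u(\lambda t,\lambda x)$. It is energy-supercritical when $\frac d2-\alpha>1$, and the positive conserved energy then gives no control at small scales.

In this regime Tao \cite{Tao} found blow-up for wave systems with a designed potential. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS1,MRRS2} obtained blow-up for the defocusing Schr\"odinger equation from imploding compressible flows. Relativistic implosions were used in the same way for the complex-valued wave equation by Shao--Wei--Zhang \cite{SWZ1,SWZ2} and Buckmaster--Chen \cite{BC}.

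Two recent works treat real solutions. Cadiot--Ionescu--Palasek \cite{CIP} proved blow-up for $(d,p)=(9,3)$, $(7,5)$, $(6,7)$, and hence in all higher dimensions. They certify numerically computed discretely self-similar profiles in interval arithmetic. Shao--Wei--Zhang \cite{SWZ3} proved blow-up for $d\ge4$ and all sufficiently large odd $p$. They perturb a relativistic implosion in spaces of analytic functions, which requires a quantitative comparison between a radius of analyticity and a Floquet growth rate.

We start from the same ansatz as \cite{SWZ3}. Our argument needs no quantitative information on either the implosion or the Floquet exponents, and so it reaches the low powers of \cite{CIP}.

\subsection{The main theorem}
Set
\[
k:=d-1,\qquad \ell:=1+2\alpha,\qquad b_*:=\frac{k}{\ell+\sqrt\ell}.
\]
Our only hypothesis is $b_*>1$. Explicitly,
\begin{equation}\label{range}
p=3,\ d\ge6;\qquad\text{or}\qquad p=5,\ d\ge5;\qquad\text{or}\qquad p\ge7,\ d\ge4 .
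\end{equation}
Let $\K_T:=\{(t,x):0\le t<T,\ |x|\le T-t\}$.

\begin{theorem}\label{main}
Assume \eqref{range}. There is $b\in(1,b_*)$ such that the following holds for every $T>0$.

(i) Equation \eqref{nlw} has a smooth real radial solution $u^*$ on $\K_T$ with
\[
(T-t)^{-\alpha}\le\max_{|x|\le T-t}|u^*(t,x)|\approx(T-t)^{-\alpha b}\qquad(0\le t<T).
\]
Its energy in $\{|x|\le T-t\}$ is $O((T-t)^{d-(\ell+1)b})$, which tends to zero.

(ii) There are real radial $u_0,u_1\in C_c^\infty(\R^d)$ whose maximal smooth solution $u$ has lifespan $T$, equals $u^*$ on $\K_T$, and extends smoothly to $([0,T]\times\R^d)\setminus\{(T,0)\}$. It is bounded outside every neighborhood of $x=0$, and $\|u(t)\|_{L^\infty}\ge(T-t)^{-\alpha}$ for $0\le t<T$.

(iii) Let $d'>d$, and let $\chi\in C_c^\infty(\R^{d'-d})$ equal $1$ for $|x''|\le2T$. The solution in $\R^{d'}$ with data $\chi(x'')(u_0,u_1)(x')$ has lifespan $T'\le T$, equals $u(t,x')$ for $|x''|\le2T-t$, and is unbounded as $t\uparrow T'$.
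\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}[(i)]
\item \emph{What is recovered from \cite{CIP}.} For the three pairs of \cite[Theorem~1.1]{CIP} we obtain radial data, blow-up at a single point at a prescribed time, the lower bound $(T-t)^{-\alpha}$, and part (iii) of that theorem. In addition, the dimension is lowered by $3$, $2$ and $2$ respectively, and radial data are available in every higher dimension.

\item \emph{What is not recovered.} That theorem also says that the solution is discretely self-similar with an analytic profile, and it gives the frequency to ten decimals. The periodicity of the scale-invariant norms and the exponent $d-2\alpha-2$ for the local energy follow from this structure. We prove none of these statements. Our solutions grow faster than the self-similar rate, and for those statements \cite{CIP} remains the only proof we know.

\item \emph{The range.} The condition $b_*>1$ is necessary for a smooth radial implosion with $b>1$ \cite{SWZ1,SWZ3}. It excludes $d=3$.
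\end{enumerate}
\end{remark}

\subsection{Strategy of the proof and the main ideas}

\subsubsection{A modulated oscillation}
Let $\varphi$ be a periodic solution of $\varphi''+\varphi^p=0$. Following Whitham's method \cite{Wh}, we look for $u\approx m^\alpha\varphi(\Phi)$, where $m$ is the Lorentzian length of $\partial\Phi$. The phase must solve the equation of an irrotational relativistic fluid. If $\Phi$ is homogeneous of degree $1-b<0$, then it diverges at the vertex of the cone and the approximation improves there. This ansatz, and corrections that are polynomial in the logarithm of time, are taken from \cite{SWZ2,SWZ3}.

\subsubsection{The self-similar phase}
The self-similar ODE has a sonic point, at which solutions are in general only finitely smooth. As $b\uparrow b_*$, this node merges with a saddle on the light cone. The resulting oscillation in $b$ was exploited in \cite{MRRS1} and analyzed in \cite{KS}, under a nondegeneracy condition on the limiting equation. The constructions in \cite{SWZ1,BC} use Taylor coefficients and barriers.

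We instead continue the solution around the sonic point in the complex plane, using the complex time familiar from unfoldings of saddle-nodes \cite{RT}. Its difference from the separatrix of the saddle winds around zero infinitely often as $b\uparrow b_*$. Whenever this difference is positive, the solution is analytic and reaches the light cone. No nondegeneracy condition has to be checked.

\subsubsection{The linear analysis}
The Hill operator $H=-\partial_s^2-p\varphi(s)^{p-1}$ makes the linearized evolution in time exponentially unstable; see Lebeau \cite{Le}. We avoid this by evolving outward from the axis, with the phase $s$ as the transverse variable. This is the spatial dynamics of Kirchg\"assner \cite{Ki}, used for wave equations by Groves--Schneider \cite{GS}. In that direction the nonnegative spectrum of $H$ gives a wave equation with a nonnegative energy. The negative spectrum is separated from zero and gives an elliptic equation. A weighted $L^2$ estimate then inverts the linearization with only polynomial loss.

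\subsection{Organization}
Section~\ref{sec:red} reduces Theorem~\ref{main} to two propositions. The first is proved in Section~\ref{sec:ode}. For the second, Section~\ref{sec:app} constructs an approximate solution and Section~\ref{sec:lin} corrects it to an exact one.

\section{Self-similar phases and the reduction to the cone}\label{sec:red}

\subsection{The phase equation}
Except in the proof of Theorem~\ref{main}, we reverse time and place the singularity at $t=0$. We write $r=|x|$, $\rho=r/t$, $\Box=\partial_t^2-\Delta$, and
\[
\langle\partial f,\partial g\rangle=f_tg_t-\nabla f\cdot\nabla g,\qquad \dv(a\,\partial f)=\partial_t(af_t)-\nabla\cdot(a\nabla f).
\]
Let $\varphi''+\varphi^p=0$, with $\varphi(0)=0$ and $\max\varphi=1$. Its zeros form a lattice $L\Z$, and $\varphi(\theta+L)=-\varphi(\theta)$.

Suppose that $m^2:=\langle\partial\Phi,\partial\Phi\rangle>0$ and $u=m^\alpha Z(t,x,\Phi)$, where $Z=Z(t,x,\theta)$. Since $p\alpha=\alpha+2$, the chain rule gives $\Box u+u^p=m^{\alpha+2}\mathcal R|_{\theta=\Phi}$, where
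\begin{equation}\label{res}
\begin{split}
\mathcal R&:=Z_{\theta\theta}+Z^p+EZ_\theta+2m^{-2}\langle\partial\Phi,\partial Z_\theta\rangle+m^{-2-\alpha}\Box(m^\alpha Z),\\
E&:=m^{-2-2\alpha}\dv(m^{2\alpha}\partial\Phi).
\end{split}
\end{equation}
The phase equation is $E=0$. Its self-similar form is the following ODE from \cite{SWZ1}:
\begin{equation}\label{ode}
(1-\rho v)^2(1-\ell q^2)\,v'=(1-v^2)\Big[\ell b(1-v^2)-\frac{kv}\rho(1-\rho v)\Big],\qquad q:=\frac{\rho-v}{1-\rho v}.
\end{equation}

\begin{definition}
A \emph{profile of exponent $b$} is an odd real-analytic solution $v$ of \eqref{ode} on an interval $[-\rho_1,\rho_1]$, $\rho_1>1$, with the following properties: $v'(0)=\ell b/d$; $|v|<1$ and $\rho v<1$; $q>0$ for $\rho>0$; and $1-\ell q^2$ has exactly one zero $\rho_s$ in $[0,\rho_1]$, which is simple.
\end{definition}

Given a profile with $b>1$, define
\[
\Phi_0:=t^{1-b}\widehat\Phi(\rho),\qquad \widehat\Phi(0)=1,\qquad\widehat\Phi'/\widehat\Phi=(b-1)v/(1-\rho v).
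\]
With $v=\tanh\eta$, we have $(-\partial_t\Phi_0,\partial_r\Phi_0)=m_0(\cosh\eta,\sinh\eta)$, where $m_0=t^{-b}\widehat m(\rho)>0$. The equality of mixed derivatives and the equation $E=0$ read, respectively,
\[
(1-\rho v)\frac{\widehat m'}{\widehat m}=bv+(\rho-v)\eta',\qquad \ell(v-\rho)\frac{\widehat m'}{\widehat m}+(1-\rho v)\eta'=\ell b-\frac{kv}\rho .
\]
Given the first identity, the second is equivalent to \eqref{ode}. Thus $\Phi_0$ solves the phase equation.

\subsection{Blow-up from a solution in the cone}

\begin{proposition}\label{profiles}
If $k>2$ and $\ell>1$, there are profiles with exponent $b<b_*$ arbitrarily close to $b_*$.
\end{proposition}

\begin{proposition}\label{cone}
Given a profile with $1<b<b_*$, there are $t_1>0$ and a real radial solution $u$ of \eqref{nlw}, smooth on $\{0<t\le t_1,\ r\le t\}$, such that, uniformly as $t\to0$,
\[
u=m_0^\alpha\big(\varphi(\Phi_0)+o(1)\big),\qquad|\partial u|\lesssim m_0^{\alpha+1}.
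\]
\end{proposition}

We use the standard local theory \cite{So}. Data in $C_c^\infty$ have a unique maximal smooth solution, which conserves energy and has finite speed of propagation. If its lifespan is finite, the solution is unbounded.

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{range}, $k\ge3$ and $b_*>1$, so both propositions apply. Since $\widehat\Phi$ is not constant, $\Phi_0(t,\cdot)$ sweeps out an interval whose length tends to infinity. Hence $\max|u(t)|\approx t^{-\alpha b}$. After decreasing $t_1$, this maximum is at least $t^{-\alpha}$, an inequality which is invariant under scaling. Rescale so that $t_1=T$, and set $u^*(t,x)=u(T-t,x)$. The energy density is $O(m_0^{\ell+1})$, and $(\ell+1)b<k$. This proves (i).

For (ii) and (iii) we use the same standard argument as \cite{CIP}. Extend the data of $u^*$ to radial functions in $C_c^\infty$. The resulting solution $u$, with lifespan $T^*$, equals $u^*$ in $\K_T\cap\{t<T^*\}$. Hence $T^*\le T$. The radial Sobolev inequality and conservation of energy give $|u(t,x)|\lesssim|x|^{1-d/2}$. If $T^*<T$, then $u$ would be bounded both inside and outside $\K_T$, which is impossible. So $T^*=T$. Near $(T,x_0)$ with $x_0\ne0$ the solution is bounded. Energy estimates in truncated cones, together with $\|u^p\|_{H^j}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{H^j}$ on balls, then bound all its derivatives there. This proves (ii).

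Finally, $u(t,x')$ solves \eqref{nlw} in $\R^{d'}$. By finite speed of propagation it agrees with the solution in (iii) for $|x''|\le2T-t$ and $t<\min(T,T')$. It is unbounded near $(T,0)$, so $T'\le T$.
\end{proof}

\section{Construction of the profiles}\label{sec:ode}

The notation introduced in this section is local to it.

\subsection{From the axis to the sonic point}
Writing $v=\rho U(z)$, $z=\rho^2$, turns \eqref{ode} into $2zU'+dU=\ell b+zh(z,U,b)$ with $h$ holomorphic. This Briot--Bouquet equation has a unique holomorphic solution near $z=0$, which depends analytically on $b$. We follow this \emph{regular solution} for $0\le b\le b_*$. For $b=0$ it is $v=0$.

For $0<\rho<1$ put $\rho=\tanh\sigma$ and $\xi=\rho^{-1}-1$. Then $q=\tanh\zeta$ with $\zeta=\sigma-\eta$, and $d\xi/d\sigma=-\xi(\xi+2)$. Equation \eqref{ode} takes the equivalent forms
\begin{equation}\label{rap}
\frac{d\eta}{d\sigma}=\frac{\ell b(1-q^2)-k(1-q-q\xi)}{1-\ell q^2},\qquad
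\frac{d\zeta}{d\sigma}=\kappa:=\frac{G_+(q)-1-\xi}{G_+(q)-G_-(q)},
\end{equation}
where
\[
G_-(q):=\frac{1-\mu}q+\mu q,\qquad G_+(q):=G_-(q)+\frac{1-\ell q^2}{kq},\qquad\mu:=\frac{\ell b}k .
\]
Let $q_0:=\ell^{-1/2}$. Since $\mu<\ell/(\ell+1)$, we have $G_\pm'<0$ on $(0,q_0]$. Moreover,
\begin{gather}
G_\pm(q_0)=1+\eps,\qquad\eps:=(\sqrt\ell-1)(1-b/b_*),\notag\\
1-G_-^2-(1-q^2)G_-'=\mu(1-\mu)(1-q^2)^2q^{-2}.\label{bar}
\end{gather}
The sonic point is $(\xi,q)=(\eps,q_0)$, and we use $\eps$ as the parameter in place of $b$.

Set $q=q_0-(\xi-\eps)w$ and $\Gamma_\pm:=(G_\pm(q)-G_\pm(q_0))/(q_0-q)$. Then
\begin{equation}\label{weq}
\xi(\xi-\eps)\frac{dw}{d\xi}=F(\xi,w,\eps):=\frac{(1-q^2)\kappa}{\xi+2}-\xi w,\qquad\kappa=\frac{\Gamma_+-1/w}{\Gamma_+-\Gamma_-}.
\end{equation}
The function $F$ is holomorphic near every point with $\xi=\eps$ and $w>0$. We introduce a time $\tau$ by
\[
\xi=\frac\eps{1-e^{\eps\tau}}\qquad(\xi=-1/\tau\ \text{ if }\eps=0),
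\]
so that \eqref{weq} becomes $dw/d\tau=F$. The interval $\xi>\eps$ corresponds to $\tau<0$, and $0<\xi<\eps$ to $\im\tau=\pi/\eps$. The strip $0<\im\tau<\pi/\eps$ is mapped onto the upper half-plane, and $|\xi|\lesssim\eps+|\tau|^{-1}$ on it.

\begin{lemma}\label{wedge}
The regular solution exists for all $\xi>\eps$, with $0<q<q_0$. As $\xi\downarrow\eps$, $w$ tends to a limit $w_\eps>0$ with $F(\eps,w_\eps,\eps)=0<F_w(\eps,w_\eps,\eps)$.
\end{lemma}

\begin{proof}
Let $b>0$. At the axis $\kappa=1-\ell b/d\in(0,1)$, so the solution starts in the wedge $G_-(q)<1+\xi<G_+(q)$, $0<q<q_0$. On the side $\kappa=0$, $q$ is stationary and $\xi$ decreases. On the side $\kappa=1$, the $\sigma$-derivative of $\xi-G_-(q)$ is the positive quantity \eqref{bar}. Thus the solution stays in the wedge while $\xi>\eps$. It follows that $q\to q_0$ and $\Gamma_+^{-1}<w<\Gamma_-^{-1}$.

At $\xi=\eps$, $F$ is concave in $w$. It is nonpositive at $\Gamma_+^{-1}$ and, by \eqref{bar}, positive at $\Gamma_-^{-1}$. So it has a single zero $w_\eps$ in $[\Gamma_+^{-1},\Gamma_-^{-1}]$, where $F_w>0$. Since $dw/d\tau=F(\eps,w,\eps)+o(1)$ as $\tau\to-\infty$, we get $w\to w_\eps$.

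For $b=0$ we have $q=\rho$, $w_\eps=1/\ell$ and $F_w=(\sqrt\ell-1)(\frac k2-1)>0$.
\end{proof}

\subsection{Continuation in complex time}
A \emph{leftward path} is the graph of a $1$-Lipschitz function of $\re\tau$, traversed with $\re\tau$ decreasing. Let $D$ be a closed disc with real center $w_*$ and radius $\varrho$, and let $a>0$. Suppose that, in a region of the $\tau$-plane lying between two graphs,
\begin{equation}\label{contr}
|F_w-a|\le a/10\quad\text{for }w\in D,\qquad|F(\xi,w_*,\eps)|\le a\varrho/10 .
\end{equation}
On a leftward path, $dw/d(-\re\tau)=-(1+ij)F$ with $j\in[-1,1]$. Hence solutions starting in $D$ remain in $D$, and the distance between two of them decays at an exponential rate at least $a/2$. Two leftward paths with the same endpoints are homotopic through such paths, by convex combination. The continuation is therefore single-valued.

We also use Schwarz reflection and the removability of bounded singularities, in two forms. For $\eps>0$, consider a bounded solution on a half-strip $\{\re\tau\le\tau',\ 0\le\im\tau\le\pi/\eps\}$ which is real on the lower edge. It is holomorphic at $\xi=\eps$ if and only if it is real at one point, hence at all points, of the upper edge. For $\eps=0$, a bounded solution near $\infty$ in $\{\im\tau\ge0\}$ which is real on both real half-lines is holomorphic at $\xi=0$.

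\begin{lemma}\label{notall}
There is no $\eps'>0$ such that the regular solution is holomorphic at the sonic point for all $\eps\in(0,\eps')$.
\end{lemma}

\begin{proof}
Fix $\eps_0\in(0,\sqrt\ell-1]$. By Lemma~\ref{wedge}, we can choose $D$ centered at $w_{\eps_0}$, and $\tau_1\ll0$, such that for $\eps$ near $\eps_0$ we have $w(\tau_1)\in D$ and \eqref{contr} holds on $\{\re\tau\le\tau_1\}$. The solution is then holomorphic at the sonic point exactly when the real-analytic function
\[
\eps\mapsto\im w\big(\tau_1+(i-1)\pi/\eps\big)
\]
vanishes. If the lemma failed, connectedness would give this property for every $\eps\in(0,\sqrt\ell-1]$.

For small $b>0$, $v$ would then be holomorphic in a fixed disc around $\rho=q_0$. On the boundary circle \eqref{ode} is regular, so $v/b$ converges there as $b\to0$. By the maximum principle, $v_1:=\partial_bv|_{b=0}$ is holomorphic at $q_0$. But $(1-\ell\rho^2)v_1'=\ell-kv_1/\rho$, so
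\[
v_1=\sum_{n\ge0}c_n\rho^{2n+1},\qquad c_0=\ell/d,\qquad(2n+d)c_n=\ell(2n-1)c_{n-1}.
\]
This series has positive coefficients and radius of convergence $q_0$. By Pringsheim's theorem it is singular at $q_0$, a contradiction.
\end{proof}

\subsection{The mismatch with the separatrix}
Now take $a=F_w(0,w_0,0)$ and a small disc $D\subset\{\re w>0\}$ centered at $w_0$. For $R$ large and $\eps\ge0$ small, $w(-R)\in D$ and \eqref{contr} holds on
\[
\Omega_\eps:=\{0\le\im\tau\le\pi/\eps,\ |\re\tau|+\im\tau\ge R\}.
\]
Consider the solutions that equal $w_0$ at $\tau=n$, continued along leftward paths. As $n\to+\infty$ they converge, uniformly in $\eps$ at each point, to a solution $W:\Omega_\eps\to D$. This is the separatrix of the saddle at $\xi=0$. It depends continuously on $\eps\ge0$.

By the contraction property, $W$ is the only $D$-valued solution on any horizontal half-line of $\Omega_\eps$ extending to $+\infty$. Hence it is real on $[R,\infty)$ and on $\{\im\tau=\pi/\eps\}$. Define
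\[
\mathcal M(\eps):=w(-R)-W(-R).
\]

\begin{lemma}\label{mismatch}
For suitable $R$, there are an integer $j\ge0$ and $\mathcal M_j\ne0$ such that $\mathcal M(\eps)=\eps^j(\mathcal M_j+o(1))$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
If $\mathcal M(0)\ne0$, take $j=0$. Otherwise, at $\eps=0$, $W$ is real on both half-lines. The regular solution $w^0$ at $\eps=0$ is then holomorphic near a small disc $|\xi|\le r_0$, which it maps into the interior of $D$. Increase $R$ so that $|\xi|<r_0$ on $\Omega_\eps$ for small $\eps$.

Let $\mathcal A_i$ be the Banach algebra of real series $\sum c_n\xi^n$ with $\sum(1+n)^i|c_n|r_0^n<\infty$. Put $A(\xi):=F_w(\xi,w^0(\xi),0)$. The map $\xi^2\partial_\xi:\mathcal A_1\to\mathcal A_0$ has index $1-2=-1$, and multiplication by $A$ is compact between these spaces. Since $A(0)\ne0$, the operator $\xi^2\partial_\xi-A$ is injective. Its range therefore has codimension one. Let $e$ be a real polynomial outside this range.

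The analytic implicit function theorem gives $\widetilde w_\eps\in\mathcal A_1$ and $\gamma(\eps)\in\R$, analytic for $\eps$ near $0$, with
\[
\xi(\xi-\eps)\widetilde w_\eps'=F(\xi,\widetilde w_\eps,\eps)+\gamma(\eps)e,\qquad\widetilde w_0=w^0,\qquad\gamma(0)=0 .
\]
The bounded function $y=\widetilde w_\eps-W$ solves $dy/d\tau=A_\eps y+\gamma e$, where $A_\eps$ is an average of $F_w$ over a segment in $D$. Integrating along a fixed leftward path gives
\[
y(-R)=\gamma(\eps)I(\eps),\qquad I(\eps):=\int_{+\infty}^{-R}\exp\Big(\int_\tau^{-R}A_\eps\Big)e(\xi(\tau))\,d\tau .
\]
By dominated convergence $I(\eps)\to I(0)$, and $A_0=A$.

We claim that $I(0)\notin\R$. Indeed, $I(0)$ is the value at $-R$ of the bounded solution of $dy/d\tau=Ay+e$ on $\Omega_0$, which is real on $[R,\infty)$. If $I(0)$ were real, this solution would be holomorphic at $\xi=0$. As the equation is linear, it would extend past $|\xi|=r_0$, and $e$ would belong to the range.

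Thus $\mathcal M=\beta+\gamma I$, where $\beta(\eps):=(w-\widetilde w_\eps)|_{\tau=-R}$ is real-valued and analytic near $\eps=0$. If $\beta\equiv\gamma\equiv0$, then $w=\widetilde w_\eps$ for all small $\eps$, contradicting Lemma~\ref{notall}. Let $j$ be the smaller of the orders of vanishing of $\beta$ and $\gamma$. Their $j$-th Taylor coefficients give $\mathcal M_j=\beta_j+\gamma_jI(0)\ne0$.
\end{proof}

\subsection{Proof of Proposition~\ref{profiles}}
Continue $w$ along the segment from $-R$ to $\tau_\eps:=-R+(i-1)\pi/\eps$. The difference $w-W$ solves a linear equation whose coefficient $\widetilde A$ satisfies $|\widetilde A-a|\le a/10$. Therefore
\[
(w-W)(\tau_\eps)=\mathcal M(\eps)\exp\int_{-R}^{\tau_\eps}\widetilde A\,d\tau,\qquad\im\int_{-R}^{\tau_\eps}\widetilde A\,d\tau\ge\frac{\pi a}{2\eps}.
\]
By Lemma~\ref{mismatch}, this difference is nonzero for small $\eps$, and a continuous choice of its argument tends to infinity as $\eps\downarrow0$. So it is real and positive for a sequence of $\eps$ tending to $0$. Fix such an $\eps$.

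Since $W(\tau_\eps)$ is real, so is $w(\tau_\eps)$, and $w$ is holomorphic at the sonic point. Since $w>0$, the function $q$ crosses $q_0$ transversally. Let $q^W$ be the solution of \eqref{rap} given by $W$ on $0<\xi<\eps$. Past the sonic point $q_0<q^W<q<1$. This ordering persists for all $\xi>0$, because $q\equiv1$ is also a solution. By \eqref{rap},
\[
\frac{d\zeta}{d\sigma}=\frac{g(q)+kq\xi}{\ell q^2-1},\qquad g(q):=kq-(d-\ell b)-\ell(b-1)q^2 .
\]
We have $g(q_0)=-kq_0\eps<0$ and $g(1)=\ell-1>0$. So $g$ has a single zero $q_1$ in $(q_0,1)$, and $g'(q_1)>0$.

As $\sigma\to\infty$, $q^W$ remains in a compact subset of $(q_0,1)$. It must then converge to the repelling equilibrium $q_1$ of the limiting equation. If $q\le q_1$ for all large $\sigma$, then $q$ also converges to $q_1$. This is impossible, since near $q_1$ the distance between two solutions increases. Hence $q>q_1$ at some point, and from then on $d\zeta/d\sigma$ has a positive lower bound.

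Thus $1-q$ and $\xi$ decay exponentially in $\sigma$. By \eqref{rap}, $\eta$ has a finite limit, so $v(1)\in(-1,1)$. At $\rho=1$ the coefficient of $v'$ in \eqref{ode} is $(1-\ell)(1-v)^2\ne0$. Therefore $v$ extends analytically beyond $\rho=1$, and it is a profile. \qed

\section{The approximate solution}\label{sec:app}

Fix a profile with $1<b<b_*$.

\subsection{The linearized phase equation}
The linearization of $\dv(m^{2\alpha}\partial\Phi)$ at $\Phi_0$ is
\[
\mathcal L\psi=\dv\big(m_0^{2\alpha}\partial\psi+2\alpha m_0^{2\alpha-2}\langle\partial\Phi_0,\partial\psi\rangle\partial\Phi_0\big).
\]
Let $\mathcal P$ be the space of polynomials in $\log t$ whose coefficients are even real-analytic functions on $[-\rho_1,\rho_1]$.

\begin{lemma}\label{solv}
For every real $\lambda_0$, $\mathcal L$ maps $t^{\lambda_0}\mathcal P$ onto $t^{\lambda_0-2-2\alpha b}\mathcal P$.
\end{lemma}

\begin{proof}
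Writing the divergence in the coordinates $(\log t,\rho)$ gives $\mathcal L(t^\lambda g)=t^{\lambda-2-2\alpha b}\mathcal L_\lambda g$. With $n:=k-2\alpha b$,
\[
\mathcal L_\lambda g=\mathsf Cg''+\Big(\mathsf C'+\frac k\rho\mathsf C+(2\lambda+n)\mathsf B\Big)g'+\lambda\Big((\lambda+n)\mathsf A+\mathsf B'+\frac k\rho\mathsf B\Big)g,
\]
where
\[
(\mathsf A,\mathsf B,\mathsf C)=\widehat m^{2\alpha}\Big(1+\frac{2\alpha}{1-v^2},\ -\rho-\frac{2\alpha(\rho-v)}{1-v^2},\ -\frac{(1-\rho v)^2(1-\ell q^2)}{1-v^2}\Big).
\]
The only singular points in $[0,\rho_1]$ are the regular singular points $0$ and $\rho_s$. Also $\mathsf A>0$, $\mathsf B(\rho_s)<0$, and $\mathsf C<0$ on $[0,\rho_s)$.

Let $f$ be even and analytic. By the Frobenius method, the even analytic solutions of $\mathcal L_\lambda g=f$ near $0$ are parametrized by $g(0)$, and are entire in $\lambda$. The analytic solutions near $\rho_s$ are parametrized by $g(\rho_s)$. They are meromorphic in $\lambda$, the denominators in the recursion being $j(j\mathsf C'+(2\lambda+n)\mathsf B)|_{\rho_s}$, $j\ge1$. Matching the two families at an intermediate point is a $2\times2$ linear system with meromorphic determinant.

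This determinant is nonzero for $\lambda\ll0$. Otherwise there is a solution of $\mathcal L_\lambda g=0$, analytic on $[0,\rho_s]$, with $g(0)=1$. The coefficient of $g$ is positive, so the maximum principle gives $g'>0$ on $(0,\rho_s)$. At $\rho_s$ the coefficient of $g'$ is also positive and $\mathsf C=0$, so $\mathcal L_\lambda g(\rho_s)>0$, a contradiction.

We thus obtain a meromorphic family $g_\lambda$ of solutions, analytic on $[-\rho_1,\rho_1]$. The residue at $\lambda_0$ of $j!\,(\lambda-\lambda_0)^{-j-1}t^\lambda g_\lambda$ belongs to $t^{\lambda_0}\mathcal P$, and $\mathcal L$ maps it to $t^{\lambda_0-2-2\alpha b}(\log t)^jf$.
\end{proof}

\subsection{The expansion}
Let $\mathcal S_n$ be the space of formal series $\sum_{j\ge n}t^{j(b-1)}P_j$ with $P_j\in\mathcal P$. In the series for $Z$ and $\mathcal R$, the coefficients also depend analytically on $\theta$ and change sign under $\theta\mapsto\theta+L$.

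\begin{lemma}\label{wkb}
There are smooth radial functions $\Phi$ and $Z$, defined for small $t$ and $\rho\le\rho_1$, such that $\Phi/\Phi_0-1$ and $Z-\varphi$ have termwise differentiable expansions in $\mathcal S_2$, and $\mathcal R$ and all its derivatives are $O(t^\infty)$. Moreover $|Z-\varphi|+|E|\lesssim t^{2(b-1)}$.
\end{lemma}

\begin{proof}
For $(\Phi,Z)=(\Phi_0,\varphi)$ we have $\mathcal R=m_0^{-2-\alpha}(\Box m_0^\alpha)\varphi\in\mathcal S_2$. Suppose inductively that $\mathcal R\in\mathcal S_n$. Write its term of order $n$ as $e(t,\rho)\varphi'+\mathcal R^\perp$, with $\mathcal R^\perp$ orthogonal to $\varphi'$ on $[0,L]$. For $n=2$ we have $e=0$.

On antiperiodic functions, the kernel of $\partial_\theta^2+p\varphi^{p-1}$ is spanned by $\varphi'$, because the second solution $\alpha\varphi+\theta\varphi'$ is unbounded. By this and Lemma~\ref{solv}, we can solve
\[
(\partial_\theta^2+p\varphi^{p-1})Z_n=-\mathcal R^\perp,\qquad m_0^{-2-2\alpha}\mathcal L\psi_n=-e,
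\]
with $Z_n\in\mathcal S_n$, $\psi_n\in\Phi_0\mathcal S_{n-1}$ and $\psi_2=0$.

Add $(\psi_n,Z_n)$ to $(\Phi,Z)$. Each factor $m^{-1}\partial$ raises the order by one, and $\partial\varphi(\theta)=0$ at fixed $\theta$. Hence the last two terms of $\mathcal R$ in \eqref{res} change by elements of $\mathcal S_{n+1}$. Modulo $\mathcal S_{n+1}$, $E$ changes by $-e$ and $Z_{\theta\theta}+Z^p$ changes by $-\mathcal R^\perp$. The new residual is therefore in $\mathcal S_{n+1}$.

Borel's lemma turns the formal series into functions. The last bound holds because $Z_2$ contains no logarithm and the expansion of $E$ is in $\mathcal S_3$.
\end{proof}

From now on, $Z$ and $\mathcal R$ are evaluated at $\theta=\Phi$.

\subsection{Comoving coordinates}
We use the coordinate $s:=\Phi$, together with a coordinate $y$ satisfying $\langle\partial\Phi,\partial y\rangle=0$. Let $\nu:=1-\ell b/d>0$. Let $\widehat y$ be the odd analytic function with $\widehat y'/\widehat y=\nu/(\rho-v)$ and $\widehat y'(0)=1$. With $\widetilde v:=-\Phi_r/\Phi_t$ and $\tau:=-\log t$, the operator
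\[
\mathcal T:=-t(\partial_t+\widetilde v\partial_r)=\partial_\tau+(\nu+\beta)\widehat y\,\partial_{\widehat y}
\]
has a smooth even coefficient $\beta$, which is $O(t^{b-1})$ with all its derivatives in $(\tau,\widehat y)$.

For small $t_0$, solve $\mathcal T\kappa=-\beta$ with $\kappa|_{t=t_0}=0$. The characteristics starting at $t=t_0$ cover $\{t\le t_0,\ \rho\le\rho_1\}$, since $\nu+\beta>0$. Differentiating the equation gives
\[
(\mathcal T+j\nu)\partial_{\widehat y}^j\kappa=O(t^{b-1})\Big(1+\sum_{1\le i\le j}|\partial^i_{\widehat y}\kappa|\Big).
\]
By Gronwall's inequality and the equation, each derivative of $\kappa$ in $(\tau,\rho)$ is $O(t_0^{b-1})$. Then $y:=t^\nu\widehat ye^\kappa$ satisfies $\mathcal Ty=0$. It labels the characteristics, and $s$ is monotone along each of them, so $(s,y)$ are coordinates. Define
\[
\gamma:=\frac\nu{b-1},\qquad R:=y+s^{-\gamma},\qquad\delta:=R^{1/\gamma},\qquad c:=m^{-1}y_r\sqrt{1-\widetilde v^2}.
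\]
We have $s\approx t^{1-b}$, $R\approx t^\nu$ and $y_r\approx t^{\nu-1}$. Consequently
\begin{equation}\label{cb}
c\approx R\delta,\qquad|\partial_s\log c|\lesssim\delta,\qquad|\partial_y\log c|\lesssim R^{-1}.
\end{equation}

By orthogonality,
\[
m^{-2-2\alpha}\dv(m^{2\alpha}\partial w)=w_{ss}+Ew_s-c^2w_{yy}+m^{-2-2\alpha}\dv(m^{2\alpha}\partial y)\,w_y .
\]
The last coefficient is $-ky_r/(m^2r)+O(c^2/R)=-kc^2/y+O(c\delta)$. Also $\Box(m^\alpha w)=m^{-\alpha}\dv(m^{2\alpha}\partial w)+w\Box m^\alpha$. Put $V:=p\varphi(s)^{p-1}$ and $H:=-\partial_s^2-V$. Then, for $r>0$, $u=m^\alpha(Z+w)$ solves \eqref{nlw} if and only if
\begin{equation}\label{corr}
Pw:=c^2\Big(w_{yy}+\frac kyw_y\Big)+Hw=\mathcal R+\beta_0w+\beta_1w_s+\beta_2w_y+\sum_{j=2}^pa_jw^j ,
\end{equation}
where
\begin{equation}\label{coef}
|\beta_0|+|\beta_1|\lesssim\delta^2,\qquad|\beta_2|\lesssim c\delta,\qquad|a_j|\lesssim1 .
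\end{equation}

Finally we extend \eqref{corr} to a half-strip. Choose $C_0\ge2$ with $y\le C_0s^{-\gamma}$ for $\rho\le\rho_1$. For large $s_0\in L\Z$, let
\[
y_1:=C_0s_0^{-\gamma},\qquad Q:=[s_0,\infty)\times[0,y_1].
\]
Let $\chi(\rho)$ be a cutoff equal to $1$ for $\rho\le1$ and to $0$ near $\rho_1$, extended by zero to the rest of $Q$. Multiply the right side of \eqref{corr} by $\chi$, and replace $c$ by $\chi c+(1-\chi)R\delta$. The equation is unchanged in the cone, while \eqref{cb} and \eqref{coef} now hold on all of $Q$. Note that $\delta\lesssim s_0^{-1}$ on $Q$.

\section{The sideways estimate and the exact solution}\label{sec:lin}

We first work on $Q':=I\times[\iota,y_1]$, where $I=[s_0,s_1]$, $s_1\in L\Z$, and $\iota>0$ is small. All bounds will be uniform in $s_1$ and $\iota$. Unlabelled norms and inner products are those of $L^2(I)$.

\subsection{The Hill operator}

\begin{lemma}\label{hill}
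There are $a,a'>0$, independent of $I$, with the following properties. The spectrum of $H$ on $I$, with Neumann conditions, lies in $[-p,-2a]\cup[0,\infty)$. Let $\Pi$ be the finite-rank projection onto the negative part. The kernels of $\Pi$ and $H\Pi$, and their derivatives of any fixed order in either variable, are $O(e^{-a'|s-s'|})$.
\end{lemma}

\begin{proof}
Divide $I$ into its $n$ cells of length $L$. On a cell, $\varphi'$ is a Neumann eigenfunction with eigenvalue $0$ and exactly one zero. So each cell has exactly one negative Neumann eigenvalue, and by Neumann bracketing $H$ has at most $n$. The restrictions of $\varphi$ to the cells lie in $H^1(I)$ and have disjoint supports. Their common Rayleigh quotient is
\[
(1-p)\int_0^L\varphi^{p+1}\Big/\int_0^L\varphi^2=:-2a<0 .
\]
Hence $H$ has $n$ eigenvalues in $[-p,-2a]$, and all the others are nonnegative.

For the kernels we use the Combes--Thomas argument \cite{CT}. Take a contour around $[-p,-2a]$ at distance $a$ from it. On this contour $(H-z)^{-1}:(H^1)^*\to H^1$ is uniformly bounded. Conjugation by $e^{\pm a's}$ changes the form of $H$ by $O(a')$, so the bound persists for small $a'$. Since $H^1\subset L^\infty$, the resolvent kernel is $O(e^{-a'|s-s'|})$. Contour integration gives the same bound for the symmetric kernel $K_j$ of $H^j\Pi$. The identity $\partial_s^2K_j=-VK_j-K_{j+1}$ then bounds the derivatives.
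\end{proof}

\subsection{The weights}
The weight must force decay as $s\to\infty$, while depending on $s$ only in a thin layer around the axis. Let
\[
h:=s^{-\gamma-2/3},\qquad Y:=y+\frac{(2h-y)_+^2}{8h},\qquad\vartheta:=\frac cY .
\]
Then $Y\approx y+h$, $\frac12\le Y_y\le1$, and $Y=y$ outside the layer $\{y\le2h\}$. We have $\delta\lesssim\vartheta\lesssim\delta^{1/3}$ on $Q$, and $\vartheta\approx s^{-1/3}$ in the layer.

Choose a smooth function $n\ge0$ on $(0,1)$, with $n(x)\le\log(1/x)$ and $|xn'(x)|\le1$, which tends to infinity as $x\to0$. For a large constant $N_0$, put
\[
N(x):=N_0+n(x),\qquad\Theta:=\exp\int_Y^1N(x)\frac{dx}x,\qquad\lambda:=-\frac{\Theta_y}\Theta\approx\frac NY ,
\]
where $N=N(Y)$. On the support of $\mathcal R$, $Y$ is bounded below by a power of $t$. We can therefore let $n$ grow so slowly that $\Theta\mathcal R=O(t^\infty)$ for every $N_0$.

We choose $N_0$ first and $s_0$ afterwards. Implicit constants are independent of both, and $o(1)$ refers to $s_0\to\infty$. Since $N-N_0\lesssim\log(1/\delta)$, we have $N^3\vartheta=o(1)$. The $s$-derivatives of $\log\Theta$ and $\log\lambda$ vanish outside the layer and are $O(N/s)=O(N\vartheta^3)$ inside it. Thus
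\begin{equation}\label{wb}
c\lambda\approx N\vartheta=o(1),\qquad|\partial_s\log\Theta|+|\partial_s\log\lambda|\lesssim\vartheta^2,\qquad|\partial_y\log c|+|\partial_y\log\lambda|\lesssim\lambda/N .
\end{equation}

Call a weight $\Omega>0$ \emph{slow} if $|\partial_s\log\Omega|\lesssim\vartheta$. Products of powers of $\Theta$, $\lambda$, $c$, $\vartheta$ and $\min(1,y/c)$ are slow. A slow weight satisfies
\[
|\Omega(s)-\Omega(s')|\lesssim(\vartheta\Omega)(s')\,e^{a'|s-s'|/4}.
\]
Lemma~\ref{hill} and Schur's test therefore give, at each fixed $y$,
\begin{equation}\label{schur}
\|\Omega\partial_s^j\Pi g\|\lesssim_j\|\Omega g\|,\qquad\|[\Omega,\Pi]g\|+\|[\Omega,H\Pi]g\|\lesssim\|\vartheta\Omega g\| .
\end{equation}
If $z=\Pi z$, commuting $\Omega$ with $H\Pi$ and with $\Pi$ yields
\begin{equation}\label{neg}
\langle Hz,\Omega^2z\rangle\le-a\|\Omega z\|^2 .
\end{equation}

\subsection{The linear estimate}
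We impose the boundary conditions
\begin{equation}\label{bc}
w_s=0\ \text{ on }\partial I,\qquad w_y=(1-\Pi)w=0\ \text{ at }y=\iota,\qquad\Pi w=0\ \text{ at }y=y_1 .
\end{equation}
With double integrals taken over $Q'$, define $\|w\|_X^2:=A+B+M$ and $\|f\|_*$ by
\begin{align*}
A&:=\iint\Big(\lambda+\frac1y\Big)\Theta^2c^2w_y^2,& B&:=\|\Theta w|_{y=\iota}\|^2,\\
M&:=\iint\lambda\Theta^2(c\lambda)^2(w^2+w_s^2),&\|f\|_*^2&:=\iint\frac{\Theta^2f^2}{\lambda c^2}.
\end{align*}

\begin{proposition}\label{lin}
Let $N_0$, and then $s_0$, be large. For every $f\in L^2(Q')$, the equation $Pw=f$ has a unique finite-energy solution satisfying \eqref{bc}, and $\|w\|_X\lesssim\|f\|_*$.
\end{proposition}

\begin{proof}
We first prove the estimate. Put $\mathsf e:=c^2w_y^2+w_s^2-Vw^2$. For a Lipschitz weight $\Omega$, multiplying the equation by $2\Omega w_y$ gives
\begin{equation}\label{en}
\Big[\int_I\Omega\mathsf e\Big]_\iota^{y_1}+\iint\Big(-\Omega_y\mathsf e+\frac{2k}y\Omega c^2w_y^2\Big)=\iint\big(\Omega(c^2)_yw_y^2-2\Omega_sw_sw_y+2\Omega fw_y\big).
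\end{equation}
As usual, this holds for finite-energy solutions by approximation. Let
\[
z:=\Pi w,\qquad\Lambda:=\lambda^{1/2}\Theta,\qquad S:=\iint\Lambda^2z^2 .
\]
By \eqref{wb},
\begin{equation}\label{small}
\iint\vartheta^2\Lambda^2(w^2+w_s^2)\lesssim N_0^{-2}M .
\end{equation}

\emph{Step 1: the bound for $M$.} Take $\Omega=\Theta^2c^2\lambda^2$, so that $-\Omega_y\ge\lambda\Omega$ by \eqref{wb}. Integrating $\partial_y(\Omega w^2)$ gives
\[
\iint\lambda\Omega w^2\le B+2\Big(A\iint\lambda\Omega w^2\Big)^{1/2},
\]
and so $\iint\lambda\Omega w^2\lesssim A+B$.

Now use \eqref{en} with $V$ replaced by $0$ and $f$ by $f+Vw$. The boundary term at $y_1$ is nonnegative. The one at $\iota$ is $O(B)$, by \eqref{bc} and \eqref{schur}. The right side is bounded by a constant times
\[
A+A^{1/2}\Big(\|f\|_*^2+\iint\lambda\Omega(w^2+w_s^2)\Big)^{1/2}.
\]
Hence
\begin{equation}\label{s1}
M\lesssim A+B+\|f\|_*^2 .
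\end{equation}

\emph{Step 2: the energy.} Take $\Omega=\Theta^2$ in \eqref{en}. At $y_1$ the weight does not depend on $s$ and $\Pi w=0$, so the boundary term is nonnegative. At $\iota$ we have $w=\Pi w$, so \eqref{schur} and \eqref{neg} give
\[
-\int_I\Theta^2\mathsf e=-\langle Hw,\Theta^2w\rangle+\int_I(\Theta^2)_sww_s\ge\frac a2B .
\]
In the interior $-\Omega_y=2\Lambda^2$. By \eqref{wb},
\[
\int_I\Lambda^2(w_s^2-Vw^2)\ge\langle H\Lambda w,\Lambda w\rangle-C\int_I\vartheta^2\Lambda^2(w^2+w_s^2).
\]
By Lemma~\ref{hill} and \eqref{schur},
\[
\langle H\Lambda w,\Lambda w\rangle\ge-p\|\Pi\Lambda w\|^2\ge-C\|\Lambda z\|^2-C\|\vartheta\Lambda w\|^2 .
\]
The three terms on the right of \eqref{en} are $O(A/N_0)$, $O(N_0^{-2}(AM)^{1/2})$ and $O(A^{1/2}\|f\|_*)$. Using \eqref{small}, we conclude that
\begin{equation}\label{s2}
A+B\lesssim\|f\|_*^2+S+N_0^{-2}M .
\end{equation}

\emph{Step 3: the negative part.} Divide $Pw=f$ by $c^2$ and apply $\Pi$. If $K$ is the kernel of $\Pi$, we obtain
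\begin{equation}\label{zeq}
Pz=g:=c^2\Pi(c^{-2}f)+\int_IK(s,s')\Big(1-\frac{c(s,y)^2}{c(s',y)^2}\Big)(Hw)(s',y)\,ds' .
\end{equation}
Integrate by parts once in $s'$. Since $c$ is slow, Schur's test gives
\[
\|\Lambda g\|\lesssim\|\Lambda f\|+\|\vartheta\Lambda w\|+\|\vartheta\Lambda w_s\| .
\]
Therefore $\iint\Lambda^2g^2\lesssim\|f\|_*^2+N_0^{-2}M$.

Let $\omega:=\min(1,y/c)$. Multiply \eqref{zeq} by $-\omega\Lambda^2z$ and integrate by parts in $y$. There are no boundary terms, because $z_y(\iota)=z(y_1)=0$. The term containing $z_y^2$ is nonnegative, and
\[
|(\omega\Lambda^2c^2)_y|+\frac ky\omega\Lambda^2c^2\lesssim\frac{Nc^2\Lambda^2}{y+c}.
\]
Thus \eqref{neg} yields
\[
\iint\omega\Lambda^2z^2\lesssim S^{1/2}\Big(\iint\Lambda^2g^2+\iint\frac{N^2c^2\lambda}{(y+c)^2}\,\Theta^2c^2z_y^2\Big)^{1/2}.
\]
The fraction is at most $N^2c\lambda/y=o(1)/y$. By \eqref{schur}, the last integral is $o(1)A$.

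It remains to treat the set where $\omega<1$. It is contained in $\{y\lesssim s^{-\gamma-1}\}$. On the latter set $c$, $\lambda$ and $\Theta$ are comparable to their values at $y=\iota$. Writing $z(y)=w(\iota)+\int_\iota^yz_y$ and using $c\lambda=o(1)$, we get
\[
\iint_{\omega<1}\Lambda^2z^2\le o(1)\Big(B+\iint\frac{\Theta^2c^2z_y^2}y\Big)\le o(1)(A+B).
\]
Altogether,
\begin{equation}\label{s3}
S\lesssim\|f\|_*^2+N_0^{-2}M+o(1)(A+B).
\end{equation}
The estimate follows from \eqref{s1}, \eqref{s2} and \eqref{s3}.

\emph{Step 4: existence.} On $Q'$, $Pw=f$ is a regular linear wave equation with time variable $y$. Solve it with Neumann conditions on $\partial I$ and data $(w,w_y)|_{y=\iota}=(g_0,0)$, where $g_0\in\operatorname{Ran}\Pi$. The map $g_0\mapsto\Pi w|_{y=y_1}$ is an affine map of a finite-dimensional space to itself. Its linear part is injective by the estimate, so it has exactly one zero.
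\end{proof}

\subsection{Proof of Proposition~\ref{cone}}

\emph{The fixed point.} By \eqref{coef}, \eqref{wb} and $\delta\lesssim\vartheta$,
\[
\|\beta_0w+\beta_1w_s+\beta_2w_y\|_*\lesssim N_0^{-1}\|w\|_X .
\]
Also $\|\mathcal R\|_*=o(1)$, by the choice of $n$.

For the nonlinear terms, note that $1\le\lambda\lesssim Y^{-2}$, $Y^{1+1/\gamma}\lesssim c\le1$ and $\Theta\ge Y^{-N_0}$. Hence, for large $N_0$, the function $\widetilde w:=\Theta^{1/2}c^{-1}w$ satisfies
\[
\|\nabla_{s,y}\widetilde w\|_{L^2(Q')}+y_1^{-1}\|\widetilde w\|_{L^2(Q')}\le o(1)\|w\|_X .
\]
The two-dimensional Sobolev inequality, on squares of side comparable to $y_1$, gives $\|\widetilde w\|_{L^{2j}(Q')}\le o(1)\|w\|_X$. By H\"older's inequality,
\[
\|w_1\cdots w_j\|_*\le\prod_{i=1}^j\|\widetilde w_i\|_{L^{2j}(Q')}\le o(1)\prod_{i=1}^j\|w_i\|_X\qquad(2\le j\le p).
\]
Fix $N_0$ and then $s_0$. Proposition~\ref{lin} and the contraction principle give a solution of \eqref{corr} and \eqref{bc} with $\|w\|_X\le1$. Since $w=\Pi w$ at $y=\iota$, \eqref{schur} also gives $\|\Theta\partial_s^jw|_{y=\iota}\|\lesssim_j1$ for every $j$.

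Extend $w$ to $0\le y\le\iota$ by its value at $\iota$, and let $s_1\to\infty$ and $\iota\to0$. A subsequence converges weakly in $H^1$, and strongly in $L^{2p}$, on bounded subsets of $Q$. The limit solves \eqref{corr} in the interior of $Q$. It obeys the same weighted bounds, including those for its trace at $y=0$.

\emph{Smoothness.} Let $u_{\rm app}:=m^\alpha Z$ and $W:=m^\alpha w$. For small $\sigma$, on the triangle $T_\sigma:=\{0<r<t<2\sigma-r\}$ we have
\begin{equation}\label{Weq}
W_{rr}+\frac krW_r-W_{tt}=G:=m^{\alpha+2}\mathcal R+(u_{\rm app}+W)^p-u_{\rm app}^p .
\end{equation}
Call a function \emph{flat} in a given norm if its norm on $T_\sigma$, with measure $dt\,dr$, is $O(\sigma^j)$ for every $j$. By dyadic decomposition, multiplication by powers of $1/t$ preserves flatness in $L^2$ and in $L^\infty$.

In the cone $Y\lesssim t^\nu$, so $\Theta$ grows faster than every power of $1/t$. The change of coordinates costs only a fixed power. Hence $W$ is flat in $H^1$, and $g(t):=W(t,0)$ is smooth, with all derivatives $O(t^\infty)$. By Sobolev's inequality, $G$ is flat in $L^2$.

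Whenever $\partial_t^jG\in L^2(T_\sigma)$, we claim that
\begin{equation}\label{side}
\sup_{0<r<\sigma}\|\nabla_{t,r}\partial_t^jW\|_{L^2(r<t<2\sigma-r)}\lesssim\|g^{(j+1)}\|_{L^2(0,2\sigma)}+\|\partial_t^jG\|_{L^2(T_\sigma)} .
\end{equation}
To see this, mollify in $t$ on a slightly smaller triangle. Since $W_r\in L^2$ excludes the homogeneous solution $r^{-k}$, we have
\begin{equation}\label{int}
W_r=r^{-k}\int_0^r(W_{tt}+G)\,r'^k\,dr' .
\end{equation}
Thus the mollified $\partial_t^jW_r$ tends to $0$ in $L^2_t$ as $r\to0$. Apply $\partial_t^j$ to \eqref{Weq}, multiply by $\partial_t^jW_r$, and integrate. The term $k/r$ and the fluxes through the two null sides have favorable signs. Removing the mollifier gives \eqref{side}.

If $\partial_t^jG$ is flat in $L^2$, then \eqref{side} and the Sobolev inequality in $t$ show that $\partial_t^jW$ is flat in $L^\infty$ and $\partial_t^{j+1}W$ is flat in $L^2$. Once this is known for all orders up to $j$, the Leibniz rule shows that $\partial_t^{j+1}G$ is flat in $L^2$. By induction, every $\partial_t^jW$ is flat in $L^\infty$. By \eqref{int}, so is $r^{-1}\partial_t^jW_r$.

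Consequently $\Delta W=W_{tt}+G$ holds across the axis in $\R^d$, and elliptic regularity gives smoothness in the open cone. Away from the axis, \eqref{Weq} bounds all $r$-derivatives inductively, so $W$ is smooth up to $r=t$. Hence $u:=u_{\rm app}+W$ solves \eqref{nlw} and is smooth on $\{0<t\le t_1,\ r\le t\}$ for small $t_1$. Finally, Lemma~\ref{wkb} gives $\Phi-\Phi_0\to0$, $m/m_0\to1$ and $Z-\varphi(\Phi)\to0$. Together with the flatness of $W$ and $\nabla_{t,r}W$, this gives the stated asymptotics. \qed

\end{document}
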